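\documentclass[a4paper]{article}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ve}{\varepsilon}
\newcommand{\vr}{\varrho}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}

\begin{document}

\title{On finding the small non-zero values of $x^3-y^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give a deterministic algorithm that finds all solutions of
$$
0<|x^3-y^2|\leq x^{1/2}, \qquad x\leq X,
$$
in positive integers, in time $O(X^{2/7+\ve})$. This improves on the
exponent $1/2$ obtained by Elkies in 2000, and the same bound holds for the
number of solutions. Under Hall's conjecture it follows that the elliptic
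curves over $\Q$ with minimal discriminant of modulus at most $K$ can be
listed in time $O(K^{5/6+\ve})$, which is optimal up to the $\ve$.
\end{abstract}

\section{Introduction}

Let $X\geq 2$ and $\eta\geq 1$ be integers, and let
$$
\cH(X;\eta)=\{(x,y)\in\N^2:\ x\leq X,\ 0<|x^3-y^2|\leq \eta x^{1/2}\},
$$
where $\N$ is the set of positive integers. The modern form of a conjecture
of Hall \cite{hall} asserts that $|x^3-y^2|\gg_\ve x^{1/2-\ve}$ whenever
$x^3\neq y^2$. It is a consequence of the $abc$ conjecture. Danilov
\cite{dan} showed that $\#\cH(X;1)$ tends to infinity with $X$, so the
exponent cannot be raised. The elements of $\cH(X;1)$ are known as good
examples of Hall's conjecture, and they make up most of the numerical
evidence on it. We are concerned here with how quickly they can all be found.

Testing each $x$ in turn takes time $X^{1+o(1)}$. Elkies \cite{elkies} used
lattice reduction in dimension three to reduce this to
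$O(X^{1/2}(\log X)^{O(1)})$ for fixed $\eta$, and his argument also gives
$\#\cH(X;\eta)\ll_\eta X^{1/2}\log X$. Other search methods have since been
devised by Jim\'enez Calvo, Herranz and S\'aez \cite{jhs}, and by Aanderaa,
Kristiansen and Ruud \cite{akr}, who completed the list of good examples up
to $10^{29}$. As far as we are aware, no exhaustive method has been shown to
run with an exponent below $1/2$. This exponent is a natural barrier, since
there are $X^{1/2}$ solutions of $x^3=y^2$, and a faster method has no time
to visit each value of $\lfloor x^{1/2}\rfloor$ even once. Our main result
passes it.

\begin{thm}\label{main}
There is a deterministic algorithm which, for every $\ve>0$, lists
$\cH(X;\eta)$ in
$$
O_\ve\big(\eta^{16/7}X^{2/7}(\eta X)^\ve\big)
$$
bit operations, using working space $(\log \eta X)^{O(1)}$. In particular
\begin{equation}\label{count}
\#\cH(X;1)\ll_\ve X^{2/7+\ve}.
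\end{equation}
\end{thm}

The running time is unconditional, and no lattice is assumed to behave
randomly. The bound \eqref{count} is presumably still far from the truth,
which should be $X^{o(1)}$. We have not implemented the algorithm.

Theorem \ref{main} has a bearing on tables of elliptic curves, through the
relation $c_4^3-c_6^2=1728\Delta$ between the invariants of a Weierstrass
equation. Brumer and McGuinness \cite{bm} predicted that the number of curves
over $\Q$ with minimal discriminant $|\Delta|\leq K$ is asymptotic to a
constant times $K^{5/6}$. Chan and Koymans \cite{ck} have recently obtained
an asymptotic formula under the $abc$ conjecture. (We know that work only at
second hand, and have not compared \eqref{count} with any intermediate
estimates in it.) To list the curves one may solve a Mordell equation for
each $\Delta$, as in \cite{bg}, or run the method of Elkies up to the bound
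$c_4\ll K^{2+\ve}$ predicted by Hall. Neither way gives an exponent of $K$
below $1$. We obtain the following result.

\begin{thm}\label{tables}
There is a deterministic algorithm which, for every $\ve>0$, lists all
$(x,y)\in\Z^2$ with
$$
0<|x^3-y^2|\leq K,\qquad x\leq K^{35/12},
$$
in $O_\ve(K^{5/6+\ve})$ bit operations. Within the same time one can list all
elliptic curves over $\Q$ whose minimal model has $|\Delta|\leq K$ and
$c_4\leq K^{35/12}$.
\end{thm}

The exponent $5/6$ is best possible, since the curves $Y^2=U^3+aU+b$ with
coprime $a\ll K^{1/3}$ and $b\ll K^{1/2}$ already give $\gg K^{5/6}$ entries.
For large $K$ the restriction on $c_4$ is vacuous under Hall's conjecture,
and indeed under any bound $|x^3-y^2|\gg x^{\gamma}$ with $\gamma>12/35$.

The proof of Theorem \ref{main} rests on the sextic
\begin{equation}\label{sextic}
F_6(u)=u^6-15xu^4+40yu^3-45x^2u^2+24xyu+27x^3-32y^2,
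\end{equation}
whose roots are the abscissae of the points of order four on
$Y^2=U^3-3xU+2y$. When $x^3-y^2$ is small, five of these roots lie near
$x^{1/2}$. A translate of $F_6$ then gives a point of $\Z^6$ in a thin box,
whose position depends only on the fractional part $\theta$ of $x^{1/2}$. The
box has volume $O(1)$ once $\theta$ is known to within $X^{-2/7}$. We search
for $\theta$ by bisection, discarding an interval as soon as its box contains
no integer point. The main task is to prove that few intervals survive.

Several ingredients have appeared before. The use of small boxes, and of the
symmetric square of a plane lattice to control them, is due to Elkies
\cite{elkies}. The polynomial $F_6$ and its second derivative occur in
\cite{akr}, evaluated at a rational approximation to $x^{1/2}$. Our lattices
are not symmetric powers, and in \S\ref{lattices} we control them by the
method of Eskin, Margulis and Mozes \cite{emm}, with exponents of the kind
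used by Benoist and Quint \cite{bq}. The boxes are constructed in
\S\ref{prelim}. In \S\ref{final} we count the surviving intervals, with the
help of a determinant estimate in the tradition of Bombieri and Pila
\cite{bp}. The two theorems are proved in \S\ref{algo} and \S\ref{deduc}.

Implied constants are effective, and are absolute unless a subscript says
otherwise. A computation is called \emph{cheap} if its cost is polynomial in
the length of its input. Besides reduction of plane lattices we need one
algorithmic result, due to Lenstra \cite{len}: given rational linear
equations and inequalities in a fixed number of unknowns, it is cheap to find
an integer solution or to show that there is none.

\section{Lattices of polynomials}\label{lattices}

This section contains the facts about lattices that we shall need. Let $P_m$
be the space of real polynomials in $u$ of degree at most $m$, where
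$m\leq 5$. We give it the Euclidean norm $\|\cdot\|$ of the coefficient
vector, and write $P_m(\Z)$ for the polynomials with integer coefficients.
For $\xi\in\R$ and $h>0$ define
$$
(\pi_m(\xi,h)p)(u)=h^{-m/2}p(\xi+hu).
$$
This map has determinant $1$. It is the action on binary forms of degree $m$
of an element of $\mathrm{SL}_2(\R)$ which does not depend on $m$.

When $h\leq 1$ is a power of $2$, let $\cD(h)$ be the set of intervals
$J=[\xi,\xi+h)\subseteq[0,1)$ with $\xi\in h\Z$, and put
$\pi_m(J)=\pi_m(\xi,h)$. Let $\ell_0,\ell_1$ be a reduced basis of $P_1(\Z)$
for the norm $\|\pi_1(J)\,\cdot\,\|$, and set
$\mu=\mu(J)=\|\pi_1(J)\ell_0\|$. Then
\begin{equation}\label{hermite}
\mu^2\leq 2/\sqrt3,\qquad \|\pi_1(J)\ell_1\|\ll\mu^{-1}.
\end{equation}

\begin{lem}\label{sym}
The polynomials $e_i=\ell_0^{m-i}\ell_1^i$, for $0\leq i\leq m$, form a basis
of $P_m(\Z)$. The matrix with columns $\mu^{2i-m}\pi_m(J)e_i$ has entries
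$O(1)$, and so has its inverse. In particular, if $p=\sum a_ie_i$ with
$a_i\in\R$, then
$$
a_i\ll\mu^{2i-m}\|\pi_m(J)p\|.
$$
\end{lem}

\begin{proof}
The $e_i$ are the images of the monomials under an element of
$\mathrm{GL}_2(\Z)$. Since
$\pi_m(J)e_i=(\pi_1(J)\ell_0)^{m-i}(\pi_1(J)\ell_1)^i$, the columns are
bounded by \eqref{hermite}. The determinant is $\pm1$, so the inverse is
bounded too.
\end{proof}

\begin{lem}\label{farey}
We have $\sum_{J\in\cD(h)}\mu(J)^{-2}\ll h^{-1}\log(2/h)$.
\end{lem}

\begin{proof}
Write $\pm\ell_0=nu-r$ with $n\geq0$, so that
$\mu^2=n^2h+(n\xi-r)^2/h$. If $n=0$ then $\mu\geq1$, and these intervals
contribute at most $h^{-1}$. Otherwise \eqref{hermite} gives
$n\ll h^{-1/2}$ and $r\ll n$. A given pair $(n,r)$ contributes at most
$$
\frac1{n^2h}\sum_{i\in\Z}\frac{1}{1+(i-r/(nh))^2}\ll\frac1{n^2h},
$$
and it remains to sum over $r$ and $n$.
\end{proof}

The next result shows that passing to a subinterval seldom makes a polynomial
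much shorter.

\begin{lem}\label{onepoly}
Let $p\in P_m$ be non-zero, let $0<\kappa\leq 2/5$ and let $L\geq2$ be an
integer. Then
$$
\frac1L\sum_{0\leq i<L}\|\pi_m(i/L,1/L)p\|^{-\kappa}\ll\|p\|^{-\kappa}.
$$
\end{lem}

\begin{proof}
Write $p=c\prod_k(u-\zeta_k)$ with complex $\zeta_k$. In bounded degree the
norm is multiplicative up to constants, whence
$$
\|p\|\asymp|c|\prod_k(1+|\zeta_k|),\qquad
\|p(s+u/L)\|\asymp|c|\prod_k(L^{-1}+|s-\zeta_k|).
$$
For $s\in[0,1]$ let $D(s)$ be the minimum of $1$ and the numbers
$L^{-1}+|s-\zeta_k|$. Comparing the two products, we find that
$$
\|\pi_m(s,1/L)p\|\gg (L^{1/2}D(s))^m\|p\|.
$$
Since $m\kappa\leq2$ we have
$(L^{1/2}D(s))^{-m\kappa}\leq1+L^{-1}D(s)^{-2}$. The lemma now follows from
$\sum_{i}D(i/L)^{-2}\ll L^2$.
\end{proof}

Let $\Lambda\subset\R^6$ be a lattice of determinant $1$. For a subgroup $W$
of rank $r$, let $d(W)$ be its covolume in its real span, with $d(0)=1$. For
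$1\leq r\leq5$ put $\beta(W)=d(W)^{-1/(r(6-r))}$, and let $\alpha(\Lambda)$
be the maximum of all the $\beta(W)$. The maximum is attained at a primitive
subgroup, and $\alpha(\Lambda)\gg1$ by Minkowski's theorem. For subgroups of
every rank $0\leq r\leq 6$ we have
\begin{equation}\label{alpha}
d(W)\geq\alpha(\Lambda)^{-r(6-r)}.
\end{equation}
If $g\in\mathrm{SL}_6(\R)$ and $g^{-1}$ has operator norm at most $G$, then
$d(gW)\geq G^{-r}d(W)$. Hence
\begin{equation}\label{distort}
\beta(gW)\leq G\beta(W),\qquad \alpha(g\Lambda)\leq G\alpha(\Lambda).
\end{equation}

We identify $\R^6$ with $P_1\oplus P_3$ as a vector space, by sending
$(c_0,\ldots,c_5)$ to
$$
\big(c_0+c_1u,\ (c_2u^2+c_3u^3+c_4u^4+c_5u^5)''\big).
$$
Let $g_{s,L}\in\mathrm{SL}_6(\R)$ correspond to
$\pi_1(s,1/L)\oplus\pi_3(s,1/L)$.

\begin{lem}\label{step}
There is an absolute constant $C_0\geq1$ such that
$$
\frac1L\sum_{0\leq i<L}\alpha(g_{i/L,L}\Lambda)^2\leq
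C_0\alpha(\Lambda)^2+O_L(1),
$$
for every integer $L\geq2$ and every lattice $\Lambda$ of determinant $1$.
\end{lem}

\begin{proof}
The weights of $\mathrm{SL}_2(\R)$ on $P_1\oplus P_3$ are
$\pm1,\pm1,\pm3$. Each exterior power of this representation is therefore
isomorphic to a direct sum of spaces $P_m$ with $m\leq5$. We fix such
isomorphisms. Let $W$ have rank $r\in[1,5]$, and take the exterior product of
a basis of $W$. One of its components has norm $\gg d(W)$. Applying Lemma
\ref{onepoly} to this component, with $\kappa=2/(r(6-r))$, we obtain
\begin{equation}\label{oneW}
\frac1L\sum_{0\leq i<L}\beta(g_{i/L,L}W)^2\ll\beta(W)^2.
\end{equation}

Let $G=G(L)\geq1$ bound the operator norms of the $g_{i/L,L}$ and their
inverses, and write $\alpha=\alpha(\Lambda)$. If $\alpha\leq G^{18}$ then the
lemma follows from \eqref{distort}, so we suppose that $\alpha>G^{18}$.

Call a primitive subgroup $W\subset\Lambda$ \emph{dominant} if
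$\beta(W)\geq\alpha/G^2$. By \eqref{distort}, each of the maxima
$\alpha(g_{i/L,L}\Lambda)$ is attained at the image of a dominant subgroup.
Suppose that $W,W'$ are distinct dominant subgroups of the same rank $r$.
Then $W\cap W'$ and $W+W'$ have ranks $r-j$ and $r+j$ for some $j\geq1$. We
combine \eqref{alpha} with the standard inequality
$d(W\cap W')d(W+W')\leq d(W)d(W')$ to get
$$
\alpha^{-2r(6-r)+2j^2}\leq(\alpha/G^2)^{-2r(6-r)}.
$$
This gives $\alpha^{2j^2}\leq G^{36}$, a contradiction. There are thus at
most five dominant subgroups, and we conclude by summing \eqref{oneW} over
them.
\end{proof}

We can now introduce the lattices that occur in our problem. Let
$h\leq\vr\leq1$ and $J=[\xi,\xi+h)\in\cD(h)$. For $p\in P_5$ write
$p(\xi+hu)=\sum c_iu^i$, and define
\begin{equation}\label{M}
M_{J,\vr}\,p=\big(\vr^{-2}h^{-1/2}(c_0,c_1),\
\vr h^{-7/2}(c_2,c_3,c_4,c_5)\big)\in\R^6.
\end{equation}
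This map has determinant $\vr^{-4}h^{-1}\cdot\vr^4h^{-14}\cdot h^{15}=1$. We
put $\Lambda_{J,\vr}=M_{J,\vr}P_5(\Z)$.

\begin{lem}\label{mean}
Let $\ve>0$. Then uniformly for $h\leq\vr\leq1$ we have
$$
\sum_{J\in\cD(h)}\alpha(\Lambda_{J,\vr})^2\ll_\ve h^{-1-\ve}.
$$
\end{lem}

\begin{proof}
Fix $\vr$, and let $S(h)$ be $h$ times the sum in question. Choose a power of
two $L=L(\ve)$ such that $4C_0\leq L^{\ve/2}$.

The subintervals of $J\in\cD(h)$ in $\cD(h/L)$ have left endpoints $\xi+sh$,
where $Ls\in\{0,\ldots,L-1\}$. On passing from $J$ to such a subinterval
$J'$, the coefficient $c_i$ is replaced by
$L^{-i}\sum_{j\geq i}\binom ji s^{j-i}c_j$. In the coordinates \eqref{M}, the
terms with $i\leq 1<j$ acquire a factor $(h/\vr)^3$, and the remaining terms
make up $g_{s,L}$. Therefore
$$
M_{J',\vr}=(1+E)g_{s,L}M_{J,\vr},\qquad \|E\|\ll_L(h/\vr)^3.
$$
There is thus a constant $c=c(L)\in(0,1]$ such that $\|E\|\leq1/2$ whenever
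$h\leq c\vr$. By \eqref{distort} and Lemma \ref{step},
\begin{equation}\label{recur}
S(h/L)\leq4C_0S(h)+O_L(1)\qquad(h\leq c\vr).
\end{equation}

Suppose next that $c\vr/L<h\leq\vr$. Then $M_{J,\vr}$ is the product of
$\pi_5(J)$ and a diagonal matrix with entries $\asymp_L1$. By Lemma
\ref{sym} and \eqref{hermite}, each non-zero element of the $r$th exterior
power of $\pi_5(J)P_5(\Z)$ has norm
$$
\gg\prod_{0\leq i<r}\mu^{5-2i}=\mu^{r(6-r)}.
$$
Hence $\alpha(\Lambda_{J,\vr})\ll_L\mu(J)^{-1}$, and Lemma \ref{farey} gives
$S(h)\ll_L\log(2/h)$ in this range.

For smaller $h$, let $k$ be maximal with $hL^k\leq c\vr$. Then $hL^k$ lies in
the range just treated, and $L^k\leq1/h$. Applying \eqref{recur} $k$ times,
we get
$$
S(h)\ll_L(4C_0)^k\log(2/h)\ll_\ve h^{-\ve},
$$
as required.
\end{proof}

\section{Preliminary reductions}\label{prelim}

Throughout this section and the next we fix an integer $T\geq3\eta$. By a
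\emph{solution} we mean a pair $(x,y)\in\N^2$ such that
$$
T\leq x^{1/2}<2T,\qquad 0<|x^3-y^2|\leq\eta x^{1/2}.
$$
We write
$$
\tau=x^{1/2},\qquad t=\lfloor\tau\rfloor,\qquad \theta=\tau-t,\qquad
\delta=y-\tau^3,
$$
so that
\begin{equation}\label{delta}
|\delta|\leq|x^3-y^2|/\tau^3\leq\eta/T^2.
\end{equation}

Together with \eqref{sextic} we consider $F_0=1$, $F_1=u$, $F_2=u^2-x$ and
\begin{align*}
F_3&=u^3-3xu+2y,\\
F_4&=u^4-6xu^2+8yu-3x^2,\\
F_5&=u^5-10xu^3+20yu^2-15x^2u+4xy.
\end{align*}
One checks directly that $F_j'=jF_{j-1}$ for $1\leq j\leq 6$, and that
\begin{equation}\label{syz}
F_4=4F_1F_3-3F_2^2,\qquad F_5=3F_1F_4-2F_2F_3.
\end{equation}
The values of $F_1,F_2,F_3$ at any one point determine $x$ and $y$, since
\begin{equation}\label{recover}
x=F_1^2-F_2,\qquad 2y=F_3-F_1^3+3xF_1.
\end{equation}
If $\delta=0$ then $F_6=(u-\tau)^5(u+5\tau)$. In general, on putting
$v=u-\tau$, we find that
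\begin{equation}\label{expand}
F_j(u)=v^{j-1}(v+j\tau)+E_j\qquad(1\leq j\leq6),
\end{equation}
where $E_1=E_2=0$ and
\begin{gather*}
E_3=2\delta,\qquad E_4=8\delta u,\qquad E_5=4\delta(5u^2+\tau^2),\\
E_6=8\delta v(5u^2+5\tau u+8\tau^2)-32\delta^2.
\end{gather*}
Thus all the $F_j$ are very small near $\tau$. For example, when
$(x,y)=(5234,378661)$ we have $t=72$, and the values of $F_1,\ldots,F_6$ at
$t$ are $72,-50,26,-12,8,-8$.

Two scales will be important. Let $h_0$ be the largest power of $2$, and
$h_1$ the smallest power of $2$, such that
\begin{equation}\label{scales}
T^4\eta^2h_0^7\leq1,\qquad T^2h_1^3\geq\eta.
\end{equation}
Then $T^2h_1^3<8\eta$, and both $h_0$ and $h_1$ are at most $1/2$.

A \emph{chain} is a sequence $z_0,\ldots,z_6\in\Z[u]$ with $z_0=1$ and
$z_j'=jz_{j-1}$. Taylor's formula reads
\begin{equation}\label{taylor}
z_j(\xi+w)=\sum_{i=0}^j\binom jiz_i(\xi)w^{j-i}.
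\end{equation}
A chain is therefore specified by the six integers $z_1(0),\ldots,z_6(0)$,
which may be chosen freely. Let $C$ be a large absolute constant, taken to be
an integer. We say that a chain \emph{fits} $J=[\xi,\xi+h)$ if
\begin{equation}\label{box}
\begin{gathered}
z_1(\xi)\geq T,\qquad |z_j(\xi)|\leq CTh^{j-1}\quad(1\leq j\leq4),\\
|z_5(\xi)|\leq C\eta,\qquad |z_6(\xi)|\leq C\eta h.
\end{gathered}
\end{equation}
We call $J$ \emph{occupied} if some chain fits it. By Lenstra's theorem it is
cheap to decide whether a given interval is occupied.

\begin{lem}\label{fits}
Let $h_1\leq h\leq\max\{h_0,h_1\}$, and let $(x,y)$ be a solution with
$\theta\in J\in\cD(h)$. If $C$ is large enough then the chain
$z_j(u)=F_j(t+u)$ fits $J$.
\end{lem}

\begin{proof}
We have $z_1(\xi)=t+\xi\geq T$. Apply \eqref{expand} with $u=t+\xi$, so that
$|v|\leq h$. The first term is $O(Th^{j-1})$, and $Th^4\ll\eta$ by
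\eqref{scales}. From \eqref{delta} and \eqref{scales} we have
$|\delta|\leq\eta/T^2\leq h^3$. Hence $E_3\ll h^3$, $E_4\ll Th^3$,
$E_5\ll\eta$ and $E_6\ll\eta h$.
\end{proof}

We fix $C$ accordingly. The hypothesis $x^3\neq y^2$ enters through the
following observation.

\begin{lem}\label{irred}
For any solution, the cubic $F_3$ has no rational root.
\end{lem}

\begin{proof}
A rational root would be an integer $n$. Then $2y=3xn-n^3$, and so
$$
4(x^3-y^2)=(x-n^2)^2(4x-n^2).
$$
The integers $x-n^2$ and $4x-n^2$ are non-zero and differ by $3x$. Thus
$|x^3-y^2|\geq3x/8$, whereas $\eta x^{1/2}\leq x/3$.
\end{proof}

We end this section by showing that an interval of length $h_1$ can always be
searched quickly, however many chains fit it.

\begin{lem}\label{bottom}
Let $J\in\cD(h_1)$. Then the solutions with $\theta\in J$ can be listed in
$O(\eta^2)$ cheap steps.
\end{lem}

\begin{proof}
Write $J=[\xi,\xi+h)$ and compute $\ell_0,\ell_1$. Since $h\leq1/2$, it
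follows from \eqref{hermite} that $\ell_0$ is not constant. Let $\sigma\in\Q$
be its root.

Let $z$ be the chain of a solution with $\theta\in J$. In the notation of
Lemma \ref{sym}, with $m=3$, we have $z_4(u)-u^4=\sum a_ie_i$ for certain
integers $a_i$. By \eqref{taylor} and \eqref{box}, the cubic
$p=z_4(u)-(u-\xi)^4$ satisfies
$$
\|\pi_3(J)p\|\ll Th^{3/2}\ll\eta^{1/2}.
$$
Lemma \ref{sym} shows that $a_2$ and $a_3$ lie within $O(\eta^{1/2})$ of the
corresponding coordinates of the known cubic $(u-\xi)^4-u^4$. We run through
the $O(\eta)$ possible pairs $(a_2,a_3)$. Since $\ell_0^2$ divides $e_0$ and
$e_1$, each pair determines the rational numbers
$$
A=z_3(\sigma)=z_4'(\sigma)/4,\qquad B=z_4(\sigma).
$$
By Lemma \ref{irred} we may discard the pair if $A=0$. According to
\eqref{syz}, the chain satisfies the linear conditions
\begin{equation}\label{linear}
z_3(\sigma)=A,\qquad z_4(\sigma)=B,\qquad
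z_5(\sigma)=3Bz_1(\sigma)-2Az_2(\sigma),
\end{equation}
together with
\begin{equation}\label{parabola}
4Az_1(\sigma)=3z_2(\sigma)^2+B.
\end{equation}

We use Lenstra's theorem to find some chain $\tilde z$ which fits $J$ and
satisfies \eqref{linear}. If there is none then the pair is discarded.
Consider
$$
\omega=\sum_{j=0}^5(-1)^j\binom5j\tilde z_j(u)z_{5-j}(u).
$$
Its derivative vanishes identically, so $\omega$ is a constant. Taking $u=0$
shows that $\omega\in\Z$. Taking $u=\xi$ shows that
$\omega\ll\eta+T^2h^3\ll\eta$. Taking $u=\sigma$, and using \eqref{linear}
for both chains, we obtain
$$
\omega=8B\big(z_1(\sigma)-\tilde z_1(\sigma)\big)
-12A\big(z_2(\sigma)-\tilde z_2(\sigma)\big).
$$
Since $A\neq0$, each of the $O(\eta)$ possible values of $\omega$ confines
$(z_1(\sigma),z_2(\sigma))$ to a known line. This line meets the parabola
\eqref{parabola} in at most two points. For each rational point of
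intersection we compute $(x,y)$ from \eqref{recover} and test it directly.
\end{proof}

\section{The main count}\label{final}

In this section we suppose that $h_1\leq h\leq h_0$, and we estimate the size
of the set $\cO$ of occupied intervals in $\cD(h)$. For each $J\in\cO$ we
choose one chain that fits $J$, and we write $f_J$ for its last member $z_6$.
This is a monic sextic with integer coefficients.

The plan is to cut $[0,1)$ into intervals on which the $f_J$ span an affine
space of dimension at most three. Such intervals are treated in
\S\ref{four} and \S\ref{three}. A longer interval on which the dimension is
larger must have a degenerate lattice, and this is exploited in
\S\ref{allscales}.

Let $I=[\xi_0,\xi_0+H)\in\cD(H)$, where $h\leq H\leq h_0$. We put
$$
\vr=\Big(\frac{\eta}{TH}\Big)^{1/3},\qquad R(H)=\Big(\frac H{h_0}\Big)^{7/6}.
$$
By \eqref{scales} we have $TH^4\leq\eta$ and $\vr^3\leq TH^2\leq1$. Thus
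$H\leq\vr\leq1$, and we may write $M_I=M_{I,\vr}$ and
$\Lambda_I=\Lambda_{I,\vr}$.

If $z$ fits an interval $J\subseteq I$ of length $h$, then \eqref{taylor} and
\eqref{box} give
$$
z_j(\xi_0)\ll TH^{j-1}\quad(1\leq j\leq4),\qquad z_5(\xi_0)\ll\eta,\qquad
z_6(\xi_0)\ll\eta H.
$$
Now let $J,J'\in\cO$ be contained in $I$, and write
$(f_J-f_{J'})(\xi_0+Hu)=\sum_{i\leq5}c_iu^i$. It follows that
$c_0,c_1\ll\eta H$ and $c_2,\ldots,c_5\ll TH^5$. Our choice of $\vr$ ensures
that
$$
\vr^{-2}H^{-1/2}\cdot\eta H=\vr H^{-7/2}\cdot TH^5=(T^4\eta^2H^7)^{1/6}
\leq R(H),
$$
whence
\begin{equation}\label{short}
\|M_I(f_J-f_{J'})\|\ll R(H).
\end{equation}

\subsection{Four intervals}\label{four}

Let $J_1,\ldots,J_4\in\cO$ be contained in $I$, with left endpoints $\xi_k$
and chosen chains $z^{(k)}$. Define
$$
\mathsf D(J_1,\ldots,J_4)=\det\big(z_j^{(k)}(\xi_0)\big)_{1\leq j,k\leq4}.
$$
Each $z_j$ is a constant multiple of a derivative of $z_6$. Hence $\mathsf D$
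is an alternating multilinear function of the four sextics $f_{J_k}$.

\begin{lem}\label{vander}
There is an absolute constant $C_1\in\N$ such that, if
$|\xi_k-\xi_l|\geq C_1h$ for all $k\neq l$, then
$$
|\mathsf D(J_1,\ldots,J_4)|\asymp T^4\prod_{k<l}|\xi_k-\xi_l|.
$$
\end{lem}

\begin{proof}
Put $w_k=\xi_0-\xi_k$ and $\mathbf m(w)=(w,w^2,w^3,w^4)^{\mathrm T}$. By
\eqref{taylor}, the $k$th column of the determinant is
$$
\sum_{i=0}^4\frac{z_i^{(k)}(\xi_k)}{i!}\,\mathbf m^{(i)}(w_k).
$$
We expand multilinearly, obtaining one term for each choice of indices
$i_1,\ldots,i_4$. Note that
$\det(\mathbf m'(w_1),\ldots,\mathbf m'(w_4))=24V$, where
$V=\prod_{k<l}(w_l-w_k)$. By \eqref{box}, the term with all $i_k=1$ has
modulus $\asymp T^4|V|$.

Consider any other term with all $i_k\geq1$, and let $a=\sum(i_k-1)\geq1$.
This term is $O(T^4h^a)$ times a partial derivative of $V$ of order $a$. Each
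linear factor of $V$ has modulus at least $C_1h$, so the derivative is
$O(|V|(C_1h)^{-a})$. The term is therefore $O(T^4|V|/C_1)$.

Finally suppose that some $i_k=0$. The $j$th entry of such a column is
$O(H^j)$, while that of a column with $i_k\geq1$ is $O(TH^{j-1})$. The term
is therefore $O(T^3H^7)$, which is $O(1)$ by \eqref{scales}. On the other
hand $T^4|V|\geq C_1^6T^4h_1^6\geq C_1^6$. The lemma follows on taking $C_1$
large enough.
\end{proof}

\subsection{Intervals spanning three dimensions}\label{three}

\begin{lem}\label{flat}
There is an absolute constant $n_0$ with the following property. Suppose that
$n\geq n_0$ intervals $J\in\cO$ are contained in $I$, and that their sextics
span an affine space $\Pi$ of dimension at most $3$. Then $\dim\Pi=3$, and
$$
n^6\ll\frac{R(H)^3}{d(M_IW)},
$$
where $W$ is the group of elements of $P_5(\Z)$ that are parallel to $\Pi$.
\end{lem}

\begin{proof}
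Order the intervals from left to right and retain every $C_1$th one. Lemma
\ref{vander} then applies to any four of those retained. In particular their
sextics are linearly independent, so that $\dim\Pi=3$.

Given four retained intervals, let $\iota\geq1$ be the index in $W$ of the
group generated by the differences $f_{J_k}-f_{J_1}$, for $k=2,3,4$. The
function $\mathsf D$ is an alternating form on the four-dimensional vector
space spanned by $\Pi$. Hence $|\mathsf D|/\iota$ is the same for all
quadruples.

From the retained intervals we form seven consecutive blocks of $m$ intervals
each, where $m\geq4$ and $m\gg n$. The diameter of a set of intervals will
mean the diameter of the set of their left endpoints. Let $\lambda$ be the
least of the diameters of the second, fourth and sixth blocks. A block of
diameter $\lambda$ contains four consecutive intervals of diameter
$O(\lambda/m)$, and for these
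$$
|\mathsf D|\ll T^4(\lambda/m)^6.
$$
If instead we take one interval from each of the first, third, fifth and
seventh blocks, then $|\mathsf D|\gg T^4\lambda^6$. This second quadruple
therefore has $\iota\gg m^6$. But Hadamard's inequality and \eqref{short}
show that $\iota\, d(M_IW)\ll R(H)^3$, and the lemma follows.
\end{proof}

\subsection{Summation over all scales}\label{allscales}

\begin{lem}\label{occupied}
Let $\ve>0$ and $h_1\leq h\leq h_0$. Then the number of occupied intervals in
$\cD(h)$ is $O_\ve(h_0^{-1}T^\ve)$.
\end{lem}

\begin{proof}
Consider the intervals $I\in\cD(H)$ with $h\leq H\leq h_0$. Let $n(I)$ be the
number of $J\in\cO$ contained in $I$. Call $I$ \emph{flat} if the
corresponding sextics lie in an affine space of dimension $3$. Every interval
of length $h$ is flat, so the maximal flat intervals partition $[0,1)$.

Let $I$ be a maximal flat interval. If it has length $h_0$ we put $I^*=I$.
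Otherwise we let $I^*$ be the dyadic interval of twice the length that
contains $I$. Write $R=R(|I^*|)$ and $\alpha=\alpha(\Lambda_{I^*})$. We claim
that
\begin{equation}\label{claim}
n(I)\ll R\alpha^2.
\end{equation}
In proving this we apply Lemma \ref{flat} to the intervals counted by $n(I)$,
regarded as subintervals of $I^*$.

Suppose first that $I^*=I$, so that $R=1$. If $n(I)<n_0$ then \eqref{claim}
holds because $\alpha\gg1$. If $n(I)\geq n_0$ then Lemma \ref{flat} and
\eqref{alpha} give $n(I)^6\ll\alpha^9$, which is sufficient.

Suppose next that $I^*\neq I$. Then $I^*$ is not flat. By \eqref{short} the
lattice $\Lambda_{I^*}$ contains four independent vectors of length $O(R)$.
Thus $\alpha^{-8}\ll R^4$ by \eqref{alpha}, or in other words
$R\alpha^2\gg1$. This proves \eqref{claim} when $n(I)<n_0$. When
$n(I)\geq n_0$, let $W$ be the group of rank $3$ from Lemma \ref{flat}. One
of our four vectors lies outside the span of $M_{I^*}W$. Adjoining it, we
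deduce from \eqref{alpha} that $\alpha^{-8}\ll R\,d(M_{I^*}W)$. Lemma
\ref{flat} now gives $n(I)^6\ll R^4\alpha^8$. Hence
$$
n(I)\ll(R\alpha^2)^{2/3}\ll R\alpha^2,
$$
which establishes \eqref{claim}.

Each $I^*$ arises from at most two maximal flat intervals. We apply Lemma
\ref{mean} at each scale $H$, with the value of $\vr$ attached to that scale.
Since $H\geq h_1\geq T^{-2/3}$, we obtain
$$
\#\cO\ll\sum_H R(H)\sum_{I\in\cD(H)}\alpha(\Lambda_I)^2
\ll_\ve \frac{T^\ve}{h_0}\sum_H\Big(\frac H{h_0}\Big)^{1/6}
\ll\frac{T^\ve}{h_0},
$$
where $H$ runs over the powers of $2$ in $[h,h_0]$.
\end{proof}

\section{The algorithm}\label{algo}

We can now prove Theorem \ref{main}. For given $x$, the admissible values of
$y$ satisfy $|y-x^{3/2}|\leq\eta/x$. The range $x<9\eta^2$ can therefore be
searched directly in $O(\eta^2)$ cheap steps. The remaining values of $x$ are
covered by the ranges $T\leq x^{1/2}<2T$, with $T=3\eta2^j\leq X^{1/2}$.

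Fix such a $T$. The simplest course is to apply Lemma \ref{bottom} to every
interval in $\cD(h_1)$. The number of cheap steps is then
\begin{equation}\label{plain}
\ll\eta^2h_1^{-1}\ll T^{2/3}\eta^{5/3}.
\end{equation}
We do this if $h_0\leq h_1$. If $h_1<h_0$, we apply the following recursive
procedure to each $J\in\cD(h_0)$.
\begin{enumerate}
\item Decide whether $J$ is occupied. If it is not, stop.
\item If $J$ has length $h_1$, list the solutions with $\theta\in J$ by Lemma
\ref{bottom}.
\item Otherwise apply the procedure to the two halves of $J$.
\end{enumerate}
By Lemma \ref{fits}, no interval containing the fractional part $\theta$ of a
solution is ever discarded. Hence every solution is found.

There are $O(\log T)$ scales, and Lemma \ref{occupied} shows that
$O_\ve(h_0^{-1}T^\ve)$ intervals are examined at each of them. In either
case, therefore, the total number of cheap steps is
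\begin{equation}\label{fast}
\ll_\ve\eta^2h_0^{-1}T^{2\ve}\ll T^{4/7+2\ve}\eta^{16/7}.
\end{equation}
Every number that occurs has $(\log\eta X)^{O(1)}$ digits, and the recursion
has depth $O(\log T)$. This gives the stated bound for the working space.
Summing \eqref{fast} over $T\leq X^{1/2}$ and adjusting $\ve$, we obtain
Theorem \ref{main}.

\section{Deduction of Theorem \ref{tables}}\label{deduc}

We may assume that $K$ is a large integer. All the pairs in question have
$x\geq-K^{1/3}$. For given $x$ the admissible values of $|y|$ form an
interval. It contains $O(K^{1/2})$ integers if $|x|\leq2K^{1/3}$, and
$O(1+Kx^{-3/2})$ integers if $x>2K^{1/3}$. The range $x\leq K^{5/6}$ can thus
be searched directly in $O(K^{5/6})$ cheap steps.

For larger $x$ we may suppose that $y>0$. We divide into ranges
$T\leq x^{1/2}<2T$, where $T$ is a power of $2$ and
$K^{5/12}/2\leq T\leq K^{35/24}$. There are three cases.

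If $T>K$ we use \eqref{fast} with $\eta=1$, noting that
$T^{4/7}\leq K^{5/6}$.

If $K^{5/6}<T\leq K$ we take $\eta=\lceil K/T\rceil$, which is at most $T/3$.
Then \eqref{plain} bounds the number of steps by $O(K^{5/3}/T)$, and this is
$O(K^{5/6})$.

If $T\leq K^{5/6}$ we use the method of Elkies \cite{elkies}, which in our
notation runs as follows. Choose a power of two $h\leq1$ such that $N=Th$
satisfies $N\asymp\max\{1,K^{1/2}/T\}$. Suppose that
$\theta\in J=[\xi,\xi+h)$, and put $z_j(u)=F_j(t+u)$. The identity
\eqref{expand} remains valid, and $|\delta|\leq K/T^3\ll Th^2$. Hence
$z_j(\xi)\ll Th^{j-1}$ for $1\leq j\leq3$, which gives
$$
\big\|\pi_2(J)\big(z_3(u)-(u-\xi)^3\big)\big\|\ll N.
$$
By Lemma \ref{sym}, the three coordinates of $z_3(u)-u^3\in P_2(\Z)$ lie in
known intervals of lengths $O(N\mu^{-2})$, $O(N)$ and $O(N\mu^2)$. This
leaves $O(N^3\mu^{-2})$ candidates, each of which is tested by means of
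\eqref{recover}. By Lemma \ref{farey} the total number of steps is
$$
\ll N^3h^{-1}\log T\ll(T+K/T)\log T\ll K^{5/6}\log K.
$$
This proves the first part of Theorem \ref{tables}.

For the second part we apply the first with $1728K$ in place of $K$. We
retain the pairs $(x,y)$ with $x\leq K^{35/12}$ that are the invariants
$(c_4,c_6)$ of an integral Weierstrass equation. This test is cheap, since
such an equation may be taken to have $a_1,a_3\in\{0,1\}$ and
$a_2\in\{0,\pm1\}$, after which $a_4$ and $a_6$ are determined.

It remains to remove the non-minimal pairs. For each retained pair $(x,y)$ we
strike out $(m^4x,m^6y)$ for $m=2,3,\ldots$, as long as this pair stays in
range. A pair with discriminant $\Delta$ is struck out at most once for each
divisor of $\Delta$. With the list kept sorted, the whole process therefore
costs $O_\ve(K^{5/6+\ve})$. The pairs that survive are exactly the invariants
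of the required minimal models, and Theorem \ref{tables} follows.

\end{document}
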